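# Online min-plus matrix–vector multiplication in $n^2/2^{\Omega(\sqrt{\log n})}$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We preprocess any real $n\times n$ matrix in $O(n^{2+\delta})$ time so that its min-plus product with any vector can be computed in $n^2/2^{\Omega(\sqrt{\log n})}$ worst-case time. Previous algorithms for general matrices saved only polylogarithmic factors. The preprocessing is randomized, and a deterministic version saves $2^{\Omega((\log n)^{1/3})}$. No fast matrix multiplication is used. This answers two questions of Abboud, Fischer, Kelley, Lovett and Meka, on online matrix–vector multiplication and on all-pairs shortest paths.

## 1. Introduction

We are given an $n\times n$ matrix $M$ over $\mathbb R\cup\{+\infty\}$ to preprocess. Vectors $v$ then arrive one at a time, and for each we must output
$$(M\star v)(x)=\min_y\,\bigl(M(x,y)+v(y)\bigr)\qquad\text{for all rows }x .$$
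This is one step of the Bellman–Ford and Viterbi algorithms. The case of entries in $\{0,+\infty\}$ is the Boolean OMv problem. The OMv conjecture [HKNS], which remains open (see [AASW]), says that no polynomial saving is possible even in that case.

### Previous results

- **Real entries.** Cairo, Farina and Rizzi [CFR] obtained query time $O(n^2/\log n)$ after polynomial preprocessing. Backurs and Tzamos [BT] obtained amortized time $n^2/2^{\Omega(\sqrt{\log n})}$, but only for matrices with at most $2^{c\sqrt{\log n}}$ distinct entries, for a small constant $c$. To our knowledge, no super-polylogarithmic saving was known for general matrices by any method.
- **Boolean entries.** Williams [W1] obtained worst-case query time $O(n^2/\log^2 n)$ after polynomial preprocessing. Larsen and Williams [LW] obtained randomized *amortized* time $n^2/2^{\Omega(\sqrt{\log n})}$ using fast matrix multiplication. Their worst-case version needs $\exp(O(n^\delta))$ preprocessing time.
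- **Offline problems.** All-pairs shortest paths (APSP) was solved in time $n^3/2^{\Omega(\sqrt{\log n})}$ by Williams [W2], and recently in truly subcubic time [AV, CIMY]. These algorithms are algebraic and need the vectors in advance. The best combinatorial bound we know of for real weights is Chan's $n^3(\log\log n)^{O(1)}/\log^3 n$ [C].

For Boolean matrix multiplication, Abboud, Fischer, Kelley, Lovett and Meka [AFKLM] obtained a combinatorial saving of $2^{\Omega((\log n)^{1/7})}$. Cui, Liu and Woodruff [CLW] improved it to $2^{\Omega(\sqrt{\log n})}$. Section 1.1 of [AFKLM] asks whether such methods extend to APSP and to OMv. Neither problem is considered in [CLW].

### New results

We use a RAM with $O(\log n)$-bit words. Real weights are only added, subtracted and compared.

**Theorem 1.** Fix $\delta\in(0,1]$. A matrix $M$ can be preprocessed in time $O(n^{2+\delta})$ so that a deterministic query algorithm computes $M\star v$, with a minimizing column for each row, within the following bounds.

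1. With randomized preprocessing, the answers are always correct. With probability $1-n^{-\omega(1)}$, *every* vector $v$ is answered in time $n^2/2^{\Omega(\sqrt{\log n})}$.
2. With deterministic preprocessing, every $v$ is answered in time $n^2/2^{\Omega((\log n)^{1/3})}$.

Both parts improve the known worst-case query time with polynomial preprocessing even for Boolean matrices.

**Corollary 2.** There are Las Vegas algorithms, using no fast matrix multiplication, for:

- min-plus matrix product, and APSP in real-weighted digraphs without negative cycles, in time $n^3/2^{\Omega(\sqrt{\log n})}$;
- Viterbi decoding of $T$ observations in any time-homogeneous $n$-state hidden Markov model, given by log-probabilities, in time $O(n^{2+\delta})+Tn^2/2^{\Omega(\sqrt{\log n})}$.

Both hold deterministically with $(\log n)^{1/3}$ in place of $\sqrt{\log n}$.

The algorithms are combinatorial in the sense that they avoid fast matrix multiplication and the polynomial method. The preprocessing does solve small convex programs, and the hidden constants are impractical. The APSP bound is new only among combinatorial algorithms.

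### Approach and credit

The central idea of [CLW] is to match the size lost in each density increment to the density gained, so that the losses telescope. Overlap between pieces is then paid for by a fractional density-weighted potential. The trade-off between size and density also appears in Kelley and Lyu [KL]. We apply these ideas to weights attached to the *query*, and combine them with two further ingredients.

- A min-cost flow gives each submatrix an additive lower bound $\phi(x)+\psi(y)$ that holds outside a sparse set. It also gives a doubly stochastic kernel $g$ on whose support the reverse inequality holds. If the lower bound rules out too few entries for a query, then the query yields a weighted rectangle that nearly avoids $g$.
- We precompute a small family of sets, called containers, such that *every* weighted rectangle avoiding $g$ has a density increment on one of them. This uses the spectral positivity argument of Kelley and Meka [KM] and Kelley, Lovett and Meka [KLM]. We observe that the argument survives a semidefinite relaxation, so its dual certificate can be computed before any query is seen.

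We use three standard results.

**(T1) Minimax [S].** Let $\mathcal A,\mathcal B$ be convex subsets of Euclidean spaces, with $\mathcal A$ compact. If $f$ is affine in each argument, then $\max_{\mathcal A}\inf_{\mathcal B}f=\inf_{\mathcal B}\max_{\mathcal A}f$.

**(T2) Convex minimization [GLS, Theorem 4.3.13].** Let $\mathcal K\subset\mathbb R^d$ be a convex body with a polynomial-time membership test. Suppose it contains a given unit ball and lies in a ball of radius $R$. Let $f$ be convex, 1-Lipschitz and computable to any precision in polynomial time. In deterministic time $\mathrm{poly}(d,\log R,\log(1/\tau))$ one can find a rational point within distance $\tau$ of $\mathcal K$ at which $f\le\min_{\mathcal K}f+\tau$.

**(T3) Symmetrization and contraction [SB, Chapter 26].** Let $f_1,\dots,f_R$ be i.i.d. vectors of norm at most $B$ in a Euclidean space, and let $\chi$ be $\Lambda$-Lipschitz. Then
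$$\mathbb E\sup_{\|a\|\le B'}\Bigl(\mathbb E\,\chi(\langle a,f_1\rangle)-\frac1R\sum_i\chi(\langle a,f_i\rangle)\Bigr)\le \frac{2\Lambda BB'}{\sqrt R}.$$

## 2. Containers

Averages, inner products and norms on a finite set use the uniform probability measure. We write $(a\otimes b)(x,y)=a(x)b(y)$, and $\sigma(C)=|C|/|X|$ for $C\subseteq X$. For an integer $L\ge2$, set
$$\lambda=10^{-10},\qquad \varepsilon=\frac{\lambda}{400},\qquad p=\frac4\varepsilon\lceil\log_2L\rceil,\qquad p^*=\frac p{p-1},\qquad r=2p-1 .$$

An *$L$-density* on $X$ is a function $a:X\to[0,L]$ with average 1. An *$L$-coupling* is a function $g:X\times Y\to\{0,\dots,L\}$ in which every row and every column has average 1. The *score* of a nonempty set $C$ is
$$s_a(C)=\frac{\langle a,1_C\rangle}{\sigma(C)^{1-1/r}} .$$
Thus a set of measure $2^{-sr}$ has score above 1 only if the average of $a$ on it exceeds $2^s$. This is how size loss is matched to density gain.

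**Theorem 3.** Let $g$ be an $L$-coupling on $X\times Y$, with $|X|,|Y|\le N$. In time $\mathrm{poly}(N,L^{rk})$ one can compute families $\mathcal C$ and $\mathcal C'$ of subsets of $X$ and $Y$, respectively, with these properties.

- **(a)** Every member has $\sigma(C)\ge L^{-r}$, and the sum of $\sigma(C)^k$ over both families is at most $L^{O(k)}$.
- **(b)** Let $a,b$ be $L$-densities with $\langle g,a\otimes b\rangle\le1/6$. Then $s_a(C)\ge1+5\varepsilon$ for some $C\in\mathcal C$, or $s_b(C)\ge1+5\varepsilon$ for some $C\in\mathcal C'$.

A randomized algorithm achieves $k=1$, with (a) always and (b) with probability at least $1-2N2^{-L}$. A deterministic algorithm achieves some $k=\Theta(\log L)$ depending only on $L$.

### 2.1 Positivity

The next lemma allows signed functions, which is what will make its dual computable.

**Lemma 4.** Let $\nu$ be a finitely supported distribution on pairs $(a,b)$ of real functions on $X$ and $Y$, each with average 1. Put
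$$K=\mathbb E_\nu[a\otimes a],\qquad K'=\mathbb E_\nu[b\otimes b],\qquad F=\mathbb E_\nu[a\otimes b].$$
Then $\|K\|_p+\|K'\|_p+\lambda\langle g,F\rangle\ge2+\lambda/3$.

*Proof.* View random variables under $\nu$ as vectors with inner product $u\cdot w=\mathbb E_\nu[uw]$. For any vectors $u_x,w_y$, sets $X_1,Y_1$ and integer $j\ge0$,
$$\mathbb E_{x,y}\bigl[1_{X_1}(x)1_{Y_1}(y)(u_x\cdot w_y)^j\bigr]=\mathbb E_x\bigl[1_{X_1}(x)u_x^{\otimes j}\bigr]\cdot\mathbb E_y\bigl[1_{Y_1}(y)w_y^{\otimes j}\bigr].\tag{1}$$

Let $S=\|K\|_p+\|K'\|_p$. Since $p$ is even, (1) and Cauchy–Schwarz give $\|F\|_p\le(\|K\|_p\|K'\|_p)^{1/2}\le S/2$. Hence
$$\langle g,F^2\rangle^{1/2}\le\langle g,F^p\rangle^{1/p}\le L^{1/p}S/2\le S.\tag{2}$$
The quantity in the lemma is therefore at least $(1-\lambda)S$, and we are done if $S\ge2+4\lambda$.

Both $K$ and $K'$ have average 1, so we may now assume $1\le\|K\|_p,\|K'\|_p\le1+4\lambda$. It suffices to show $\langle g,F\rangle\ge1/3$.

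Let $\bar a=\mathbb E_\nu a$. Then $\bar a(x)=\mathbb E_{x'}K(x,x')$, so $\|\bar a-1\|_2^2\le(1+4\lambda)^2-1\le9\lambda$. By Chebyshev's inequality, $X_1=\{\bar a\ge0.99\}$ misses at most a $10^{-5}$ fraction of $X$. For $x\in X_1$ put $u_x=a(x)/\bar a(x)-1$. Define $\bar b$, $Y_1$ and $w_y$ in the same way. On these sets,
$$K(x,x')=\bar a(x)\bar a(x')(1+u_x\cdot u_{x'}),\qquad F(x,y)=\bar a(x)\bar b(y)(1+u_x\cdot w_y).$$

The moments $m_j=\mathbb E_{x,x'}[1_{X_1}(x)1_{X_1}(x')(u_x\cdot u_{x'})^j]$ are nonnegative by (1). For the even integer $\ell=p/2$, it follows that
$$2^\ell m_\ell\le\sum_j\binom pj m_j\le\Bigl(\frac{1+4\lambda}{0.99^2}\Bigr)^{p}\le1.05^\ell .$$
The same bound holds on the $Y$ side. By (1) and Cauchy–Schwarz,
$$\mathbb E\bigl[1_{X_1\times Y_1}(u_x\cdot w_y)^\ell\bigr]\le0.525^\ell .$$

Consider the probability measure with density $g$. The pairs in $X_1\times Y_1$ with $|u_x\cdot w_y|>0.6$ have measure at most $L(7/8)^\ell\le10^{-5}$. The marginals are uniform, so the complement of $X_1\times Y_1$ has measure at most $2\cdot10^{-5}$. Thus $F\ge0.99^2\cdot0.4>0.39$ outside a set of measure at most $10^{-4}$. Applying Cauchy–Schwarz and (2) on that set gives
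$$\langle g,F\rangle\ge0.39(1-10^{-4})-10^{-2}S>1/3.\qquad\square$$

### 2.2 One certificate for all queries

**Lemma 5.** In deterministic time $\mathrm{poly}(N,p)$ one can compute nonnegative rational functions $\rho$ and $(h_x)_{x\in X}$ on $X$, and $\rho'$ and $(h'_y)_{y\in Y}$ on $Y$, each of $p^*$-norm at most 1, with the following property. If $a,b$ are $L$-densities with $\langle g,a\otimes b\rangle\le1/6$, then
$$\mathbb E_x\bigl[a(x)\rho(x)\langle h_x,a\rangle\bigr]\ge1+20\varepsilon,\tag{3}$$
or the analogous inequality holds for $b,\rho',h'$.

*Proof.* For real matrices $H$ on $X\times X$ and $H'$ on $Y\times Y$, consider
$$\langle H,K\rangle+\langle H',K'\rangle+\lambda\langle g,F\rangle .$$
The triples $(K,K',F)$ of Lemma 4 form a convex set. For each triple, the maximum over $\|H\|_{p^*},\|H'\|_{p^*}\le1$ is at least $2+\lambda/3$. By (T1), a single such pair $(H,H')$ works for all triples. By scaling and continuity, this pair satisfies
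$$\langle H,a\otimes a\rangle+\langle H',b\otimes b\rangle+\lambda\langle g,a\otimes b\rangle\ge(2+\lambda/3)(\mathbb Ea)^2\tag{4}$$
for all real $a,b$ with $\mathbb Ea=\mathbb Eb$.

Let $\mathcal K$ be the convex set of pairs that satisfy (4) and have entries of absolute value at most $10N^2$. It contains the pair just found. Membership amounts to testing whether a rational quadratic form is positive semidefinite on a hyperplane.

The set $\mathcal K$ also contains every pair entrywise within 1 of $(5|X|I,\,5|Y|I)$. Indeed, for such a pair the left side of (4) is at least $4\|a\|_2^2+4\|b\|_2^2-\lambda\|a\|_2\|b\|_2\ge3(\mathbb Ea)^2$.

Apply (T2) to $\max(\|H\|_{p^*},\|H'\|_{p^*})$ with $\tau=\lambda/100$. We get a rational pair $(\tilde H,\tilde H')$ with norms at most $1+\tau$, entrywise within $\tau$ of a point of $\mathcal K$. For $a,b$ as in the lemma,
$$\langle\tilde H,a\otimes a\rangle+\langle\tilde H',b\otimes b\rangle\ge2+\lambda/6-2\tau .$$
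So one of the two terms is at least $1+\lambda/12-\tau$.

Choose rationals $\rho_0(x)$ with $\|\tilde H(x,\cdot)\|_{p^*}<\rho_0(x)\le\|\tilde H(x,\cdot)\|_{p^*}+\tau$. Set $h_x=|\tilde H(x,\cdot)|/\rho_0(x)$ and $\rho=\rho_0/(1+2\tau)$, and do the same on $Y$. The lemma follows because
$$\frac{1+\lambda/12-\tau}{1+2\tau}\ge1+\frac{\lambda}{20}=1+20\varepsilon.\qquad\square$$

### 2.3 From functions to sets

For a function $h$ on $X$, let $T_j(h)$ be the set of $j$ points where $h$ is largest, with ties broken by index. Let $J$ be the set of integers $j\ge L^{-r}|X|$ of the form $\lfloor|X|(1+\varepsilon)^{-i}\rfloor$ with $i\ge0$. Then $|J|\le N$ and $|J|=O(\log^2L)$.

The following is a form of the dyadic sifting step of [CLW, KL].

**Lemma 6.** Suppose $h\ge0$, $\|h\|_{p^*}\le1$, and $a$ is an $L$-density with $\langle h,a\rangle\ge1+9\varepsilon$. Then $s_a(T_j(h))\ge1+6\varepsilon$ for some $j\in J$.

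*Proof.* Let $\sigma_t=\sigma(\{h>t\})$ and $u(t)=\max(1,t)^{1/(p-1)}$. Then $\int_0^\infty u^{1-r}dt=2$. Young's inequality gives $h\le h^{p^*}+1/p$, so
$$\int_0^\infty\sigma_t\,u(t)\,dt\le\mathbb E[h\,u(h)]=\mathbb E\max(h,h^{p^*})\le1+1/p .$$
By Hölder's inequality, $\int_0^\infty\sigma_t^{1-1/r}dt\le(1+1/p)2^{1/r}\le1+\varepsilon$.

Since $\langle h,a\rangle=\int_0^\infty\langle a,1_{h>t}\rangle\,dt$, some nonempty level set $C$ has score at least $(1+9\varepsilon)/(1+\varepsilon)>1$. Its score is also at most $L\sigma(C)^{1/r}$, so $\sigma(C)\ge L^{-r}$. Hence some $j\in J$ satisfies $|C|\le j\le(1+\varepsilon)|C|$. The set $T_j(h)$ contains $C$, so its score is at least $(1+9\varepsilon)/(1+\varepsilon)^2\ge1+6\varepsilon$. $\square$

### 2.4 Proof of Theorem 3

We construct $\mathcal C$ so that every $L$-density satisfying (3) has score at least $1+5\varepsilon$ on some member. The construction of $\mathcal C'$ is symmetric.

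First put $T_j(\rho)$ into $\mathcal C$ for each $j\in J$. By Lemma 6, this handles every $a$ with $\langle\rho,a\rangle\ge1+9\varepsilon$.

For any other $a$ satisfying (3), let $G=\{x:\langle h_x,a\rangle\ge1+9\varepsilon\}$. Since $a\le L$ and $\langle h_x,a\rangle\le L$,
$$1+20\varepsilon\le(1+9\varepsilon)^2+L^2\,\mathbb E[\rho1_G].$$
Hence $\mathbb E[\rho1_G]\ge\varepsilon/L^2$.

Form a multiset with $\lceil\rho(x)\rceil$ copies of each $x$. It has at most $2|X|$ elements. Pad it with arbitrary elements of $X$ until its size is a power of two that is at most $4|X|$, and let $z$ be a uniform element. Then $\Pr[z\in G]\ge\varepsilon/(4L^2)$.

Fix $\zeta=L^{-O(1)}$, depending only on $L$, with $\zeta\le\varepsilon/(4L^2|J|)$. By Lemma 6 and pigeonhole, some $j\in J$ satisfies
$$\Pr_z\bigl[s_a(T_j(h_z))\ge1+6\varepsilon\bigr]\ge\zeta.\tag{5}$$

Call a list $z_1,\dots,z_R$ a *net for $j$* if every $L$-density satisfying (5) has $s_a(T_j(h_{z_i}))\ge1+5\varepsilon$ for some $i$. It suffices to find a net for each $j\in J$ and to add the sets $T_j(h_{z_i})$ to $\mathcal C$.

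Fix $j$, and put $\sigma=j/|X|$ and $f_z=\sigma^{-(1-1/r)}1_{T_j(h_z)}$. Then
$$s_a(T_j(h_z))=\langle a,f_z\rangle,\qquad\|f_z\|_2^2\le1/\sigma,\qquad\|a\|_2^2\le L .$$

**Randomized net.** Let $\chi$ be 0 below $1+5\varepsilon$, be 1 above $1+6\varepsilon$, and be linear in between. Draw $R=\lceil16L/(\sigma\varepsilon^2\zeta^2)\rceil$ independent samples.

The supremum in (T3), with $B'=\sqrt L$, is nonnegative (take $a=0$) and has expectation at most $\zeta/2$. It is at least $\zeta$ whenever the sample is not a net. So the sample is a net with probability at least $1/2$.

Concatenating $L$ independent samples reduces the failure probability to $2^{-L}$. These sets contribute $LR\sigma=L^{O(1)}$ to the sum in (a).

**Deterministic net.** Choose $k=\Theta(\log L)$ with $\zeta(1+6\varepsilon)^k\ge(1+5\varepsilon)^k+1$, and let $R=\lceil(L/\sigma)^k\rceil$. The vector $d_z=f_z^{\otimes k}-\mathbb E_{z'}f_{z'}^{\otimes k}$ has mean zero and mean squared norm at most $\sigma^{-k}$.

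Choose each $z_i$ in turn to minimize $\|d_{z_1}+\dots+d_{z_i}\|_2^2$. This is the greedy form of Maurey's sampling argument. By averaging, the final value is at most $R\sigma^{-k}$. Pairing the sum with $a^{\otimes k}$ and using (5) gives
$$\frac1R\sum_i\langle a,f_{z_i}\rangle^k\ge\mathbb E_z\langle a,f_z\rangle^k-1\ge(1+5\varepsilon)^k .$$
So the list is a net. It contributes $R\sigma^k\le L^k+1$ to the sum in (a). The greedy choices need only the inner products of the vectors $f_z^{\otimes k}$. Up to a common factor, these are the integers $|T_j(h_z)\cap T_j(h_{z'})|^k$.

Summing the contributions and failure probabilities over $j\in J$ and both sides proves the theorem. $\square$

## 3. Preprocessing one block

We now treat an $N\times N$ matrix $M$, where $N$ is a large power of 16, and allow $N^{O(1)}$ preprocessing time.

We may assume that all entries of $M$ and $v$ are finite. To arrange this, work in the lexicographically ordered group $\mathbb Z\times\mathbb R$, replacing $w\in\mathbb R$ by $(0,w)$ and $+\infty$ by $(1,0)$. An output with positive first coordinate means $+\infty$.

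For an integer $D$, put $L=\varepsilon^{-D}$. Then $r=\Theta(D)$, and the parameter $k$ of Theorem 3 is 1 or $\Theta(D)$. Take $D$ maximal with $2^{BkD^2}\le N$, where the constant $B$ is large enough that every quantity written $2^{O(kD^2)}$ below is at most $N^{1/16}$. Thus
$$D=\Theta(\sqrt{\log N})\ \text{ (randomized)},\qquad D=\Theta\bigl((\log N)^{1/3}\bigr)\ \text{ (deterministic)}.$$
We will answer queries in time $N^2/2^{\Omega(D)}$.

**Lemma 7.** For nonempty $X,Y\subseteq[N]$, one can compute in deterministic time $N^{O(1)}$ an $L$-coupling $g$, weights $\phi$ on $X$ and $\psi$ on $Y$, and a set $P\subseteq X\times Y$ of *probes*, such that:

1. The *exceptional set* $\mathcal E=\{(x,y)\in X\times Y:M(x,y)<\phi(x)+\psi(y)\}$ has size at most $|X||Y|/L$.
2. $|P|\le3N^{7/4}$, and $M(x,y)\le\phi(x)+\psi(y)$ for every probe.
3. Every rectangle $U\times V\subseteq X\times Y$ disjoint from $P$ has $\sum_{U\times V}g\le2LN^{15/8}$.

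*Proof.* Give each row supply $|Y|$ and each column demand $|X|$. Give each arc $x\to y$ capacity $L$ and cost $M(x,y)$. The all-ones flow is feasible. Successive shortest paths finds an integral min-cost flow $g$ in at most $N^2$ augmentations, and $g$ is an $L$-coupling.

The residual graph has no negative cycle. Let $d$ be the distance in it from a new source joined to every vertex at cost 0. Put $\phi=-d$ on $X$ and $\psi=d$ on $Y$. The triangle inequality on residual arcs gives
$$g(x,y)<L\ \Rightarrow\ M(x,y)\ge\phi(x)+\psi(y),\qquad g(x,y)>0\ \Rightarrow\ M(x,y)\le\phi(x)+\psi(y).$$
Since $\sum g=|X||Y|$, part 1 follows.

Let $Z_{xy}$ be 4-wise independent bits with mean $\kappa=N^{-1/4}$. Put $P=\{g>0,\ Z=1\}$ and $\Gamma_{xy}=g(x,y)(1-Z_{xy}/\kappa)$. The entries of $\Gamma$ have mean 0, second moment at most $L^2/\kappa$, and fourth moment at most $L^4/\kappa^3$. In
$$\operatorname{tr}\bigl((\Gamma\Gamma^{\mathsf T})^2\bigr)=\sum\Gamma_{xy}\Gamma_{x'y}\Gamma_{x'y'}\Gamma_{xy'},$$
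only terms with $x=x'$ or $y=y'$ have nonzero mean. The expected trace is therefore at most $L^4(2N^3\kappa^{-2}+N^2\kappa^{-3})\le3L^4N^{7/2}$.

By Markov's inequality, some outcome has $|P|\le3N^{7/4}$ and trace at most $9L^4N^{7/2}$. We find one by enumerating the standard sample space of cubic polynomials over $\mathbb F_{N^2}$. For this outcome the largest singular value of $\Gamma$ is at most $2LN^{7/8}$. On a rectangle disjoint from $P$ we have $\Gamma=g$, which gives part 3. $\square$

**The stored tree.** Each *node* is a rectangle $X\times Y$, with *area* $A=|X||Y|/N^2$. The root is $[N]\times[N]$, at level 0. A node is *live* if its level is less than $D$ and $A\ge2^{-rD}$.

At each live node we store $\phi,\psi,\mathcal E,P$ from Lemma 7, and the families $\mathcal C,\mathcal C'$ that Theorem 3 gives for $g$. The children of a live node are $C\times Y$ for $C\in\mathcal C$ and $X\times C$ for $C\in\mathcal C'$. Other nodes have no children.

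By Theorem 3(a), the sum of $A^k$ over a level grows by a factor of at most $L^{O(k)}$ per level. So the number of live nodes is at most $DL^{O(kD)}2^{krD}=2^{O(kD^2)}$. Each family has at most $L^{O(k)}L^{rk}=2^{O(kD^2)}$ members. The preprocessing takes time $N^{O(1)}$.

We say that it *succeeds* if Theorem 3(b) holds at every live node.

## 4. Answering a query

Given $v$, we first build a fractional partition of $[N]^2$ into weighted rectangles, called the *plan*. Almost all of its mass will lie in rectangles where only exceptional entries can improve on values already seen. We then round the plan to a true partition.

Fix an integer constant $m\ge1$ so large that $\theta=1/(m+1)$ satisfies
$$\theta+\varepsilon^{-\theta}(1-\varepsilon^2/16)\le1-\varepsilon^2/32.\tag{6}$$
Put $q=1+1/m$, so that $1/q=1-\theta$. Put $\xi=1-\varepsilon/(4m)$ and $\eta=1-\xi^m$. Then $\varepsilon/8\le\eta\le\varepsilon/4$.

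### 4.1 The plan

A *state* consists of a node $X\times Y$ and nonzero functions $\alpha,\beta:[N]\to[0,1]$ supported in $X$ and $Y$. Let $\pi$ and $\pi'$ be the probability distributions proportional to $\alpha^q$ and $\beta^q$. The initial state is the root with $\alpha=\beta=1$, and has depth 0.

To *split $\alpha$ along* disjoint sets $W_1,\dots,W_s$ with union $W$ means to write
$$\alpha=\alpha_0+\alpha_1+\dots+\alpha_s,\qquad\alpha_0=\alpha\,(1-\eta1_W),\qquad\alpha_i=\eta\,\alpha1_{W_i}\quad(i\ge1).$$
Splitting $\beta$ is defined in the same way.

A state is *abandoned* if its depth is $D$ or its area is below $2^{-rD}$. Every other state is *expanded* by the first applicable move below, and its successors have depth one greater. A state's depth is at least the level of its node, so expanded states have live nodes.

**Certify.** Evaluate $M(x,y)+v(y)$ on the probes and on one column of $X\times Y$. Let $t(x)$ be the least of these values in row $x$. Put
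$$f(x)=\phi(x)-t(x),\qquad f'(y)=\psi(y)+v(y).$$
Let $\gamma$ be the largest value of $f$ with $\pi(f\ge\gamma)\ge\varepsilon$. Set $U=\{f\ge\gamma\}$ and $V=\{f'\ge-\gamma\}$. The move applies if $\pi'(V)\ge\varepsilon$.

In that case split $\alpha$ along $U$, and in the branch $\alpha_1$ split $\beta$ along $V$. The successors are $(\alpha_0,\beta)$ and $(\alpha_1,\beta_0)$, at the same node. The remaining piece $(\alpha_1,\beta_1)$ is a *certified leaf*. It is supported in $U\times V$, where $f(x)+f'(y)\ge0$. Therefore
$$M(x,y)+v(y)\ge t(x)\qquad\text{for all }(x,y)\in(U\times V)\setminus\mathcal E.\tag{7}$$

**Zoom on rows.** Start with $W=\emptyset$ and scan $\mathcal C$ once. Whenever
$$\pi(C\setminus W)\ge(1+\varepsilon)\,\sigma(C)^{1-1/r},\tag{8}$$
record $C_i=C$ and $W_i=C\setminus W$, and add $W_i$ to $W$. The move applies if $\pi(W)\ge\varepsilon$ at the end.

In that case split $\alpha$ along the sets $W_i$. The successors are $(\alpha_0,\beta)$ at the same node, and $(\alpha_i,\beta)$ at the child $C_i\times Y$ for each $i\ge1$.

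**Zoom on columns.** This is symmetric. It uses $\mathcal C'$ and $\pi'$, and builds a set $W'$.

If no move applies, we discard the plan and answer the query by brute force.

**Lemma 8.** If the preprocessing succeeded, some move always applies.

*Proof.* We first claim that $|X|\max\pi\le\varepsilon^{-i}$ at depth $i$, and likewise for $\pi'$. There are three ways in which $\alpha$ can change.

- Passing to $\alpha_0$ multiplies $|X|\max\pi$ by at most $(1-\eta)^{-q}\le2$.
- Passing to $\alpha_1$ in a certify move multiplies it by at most $1/\pi(U)\le1/\varepsilon$.
- Passing to a child in a zoom multiplies it by at most $\sigma(C_i)/\pi(W_i)\le1$, by (8).

This proves the claim.

Now suppose that no move applies. Put
$$U_0=\{f\le\gamma\}\setminus W,\qquad V_0=\{f'<-\gamma\}\setminus W'.$$
By maximality of $\gamma$ we have $\pi(f>\gamma)<\varepsilon$. Since all three moves fail, both $\pi(U_0)$ and $\pi'(V_0)$ exceed $1-2\varepsilon$. Define
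$$a=\frac{|X|\,\pi\,1_{U_0}}{\pi(U_0)},\qquad b=\frac{|Y|\,\pi'\,1_{V_0}}{\pi'(V_0)}.$$
These are bounded by $2\varepsilon^{-(D-1)}\le L$, so they are $L$-densities on $X$ and $Y$.

Every probe satisfies $f(x)+f'(y)\ge M(x,y)+v(y)-t(x)\ge0$, whereas $f(x)+f'(y)<0$ on $U_0\times V_0$. So $U_0\times V_0$ contains no probe. By Lemma 7(3),
$$\langle g,a\otimes b\rangle\le\frac{L^2\cdot2LN^{15/8}}{|X||Y|}\le2L^3\,2^{rD}N^{-1/8}\le\frac16 .$$

On the other hand, $W$ only grows during the scan, and it contains every recorded set. So (8) fails for every $C\in\mathcal C$ with the final $W$. This gives $s_a(C)<(1+\varepsilon)/(1-2\varepsilon)<1+5\varepsilon$. The same holds for $b$ and $\mathcal C'$, contradicting Theorem 3(b). $\square$

### 4.2 Little mass is abandoned

Norms of $\alpha$ and $\beta$ are taken over $[N]$. The *mass* and *potential* of a state of area $A$ are
$$\mu=\|\alpha\|_1\|\beta\|_1,\qquad\Phi=A^{\theta(1-1/r)}\|\alpha\|_q\|\beta\|_q .$$
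Initially $\Phi=1$. Hölder's inequality gives
$$\mu\le A^\theta\|\alpha\|_q\|\beta\|_q=A^{\theta/r}\,\Phi.\tag{9}$$

**Lemma 9.** There is an absolute constant $c>0$ such that the successors of an expanded state have total potential at most $(1-c)\Phi$. Their total area is at most $2A$.

*Proof.* Consider a split of $\alpha$, and write $\omega=\pi(W)$. Since $1<q\le2$, we have $(1-\eta)^q\le(1-\eta)(1-(q-1)\eta)$. Together with $(1-x)^{1/q}\le1-x/q$, this gives
$$\frac{\|\alpha_0\|_q}{\|\alpha\|_q}=\bigl(1-\omega(1-(1-\eta)^q)\bigr)^{1/q}\le1-\eta\omega(1-\theta\eta).$$
For $i\ge1$ we have $\|\alpha_i\|_q/\|\alpha\|_q=\eta\,\pi(W_i)^{1-\theta}$.

*Zoom.* By (8), the potential of the $i$-th child, divided by $\Phi$, is
$$\eta\,\pi(W_i)\Bigl(\frac{\sigma(C_i)^{1-1/r}}{\pi(W_i)}\Bigr)^{\theta}\le\eta\,\pi(W_i)(1+\varepsilon)^{-\theta}\le\eta\,\pi(W_i)(1-\theta\varepsilon/2).$$
The total ratio over all successors is thus at most
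$$1-\eta\omega\theta(\varepsilon/2-\eta)\le1-\eta\theta\varepsilon^2/4 .$$
Also $\sum_i\sigma(C_i)\le\sum_i\pi(W_i)\le1$, which gives the area bound.

*Certify.* Here $\omega=\pi(U)\ge\varepsilon$, and $\|\beta_0\|_q/\|\beta\|_q\le1-\eta\varepsilon/2\le1-\varepsilon^2/16$. By (6), the total ratio is at most
$$1-\eta\omega(1-\theta)+\eta\omega\,\varepsilon^{-\theta}(1-\varepsilon^2/16)\le1-\eta\varepsilon^3/32 .$$
There are two successors, each of area $A$. $\square$

By Lemma 9, the states at depth $D$ have total potential at most $(1-c)^D$. All abandoned states together have total potential at most 1. By (9), every state has $\mu\le\Phi$, and a state of area below $2^{-rD}$ has $\mu\le2^{-\theta D}\Phi$. Hence
$$\sum_{\text{abandoned}}\mu\le(1-c)^D+2^{-\theta D}.\tag{10}$$

The area bound in Lemma 9 gives
$$\sum_{\text{expanded}}A\le2^D.\tag{11}$$
So at most $2^{(r+1)D}$ states are expanded, and the whole plan has size $2^{O(kD^2)}$.

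### 4.3 Rounding the plan

View the plan as a tree in which each internal vertex splits either $\alpha$ (a row vertex) or $\beta$ (a column vertex). A certify move contributes two internal vertices. Each leaf $\ell$ is certified or abandoned, and carries functions $\alpha_\ell,\beta_\ell$.

**Lemma 10.** In time $2^{O(kD^2)}N\log^{O(1)}N$ one can compute sets $U_\ell\subseteq\operatorname{supp}\alpha_\ell$ and $V_\ell\subseteq\operatorname{supp}\beta_\ell$ such that the rectangles $U_\ell\times V_\ell$ partition $[N]^2$ and
$$\sum_{\ell\text{ abandoned}}|U_\ell||V_\ell|\le N^2\sum_{\ell\text{ abandoned}}\mu_\ell .$$

*Proof.* A *strategy* for row $x$ chooses, at each row vertex with $\alpha(x)>0$, a child with $\alpha_i(x)>0$. Let $U_\ell$ be the set of rows whose strategies follow the path to $\ell$ at all of its row vertices. Define column strategies and $V_\ell$ symmetrically. For any strategies, each pair $(x,y)$ reaches exactly one leaf, so the rectangles form a partition.

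If row $x$ chose child $i$ with probability $\alpha_i(x)/\alpha(x)$, independently at each vertex, then $\Pr[x\in U_\ell]=\alpha_\ell(x)$. Give $x$ a strategy minimizing
$$\sum_{\ell\text{ abandoned}}1[x\in U_\ell]\sum_y\beta_\ell(y).$$
The minimum is at most the expectation under the random strategy. One bottom-up pass finds it, taking minima at row vertices and sums at column vertices. Summing over $x$, we get
$$\sum_{\ell\text{ abandoned}}|U_\ell|\sum_y\beta_\ell(y)\le N^2\sum_{\ell\text{ abandoned}}\mu_\ell .$$

Now give each column $y$ a strategy minimizing $\sum_{\ell\text{ abandoned}}1[y\in V_\ell]\,|U_\ell|$. The same comparison with a random strategy gives the claim. $\square$

### 4.4 Output and running time

After building and rounding the plan, evaluate $M(x,y)+v(y)$ on:

- the exceptional set of every expanded state;
- the rectangle $U_\ell\times V_\ell$ of every abandoned leaf.

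For each row, output the least value evaluated at any point of the query, together with its column.

**Correctness.** A pair $(x,y)$ that was never evaluated lies in a certified leaf and is not exceptional there. By (7), its value is at least $t(x)$, which is an evaluated value in row $x$.

**Arithmetic.** In any state, the nonzero values of $\alpha$ have the form $\eta^i\xi^{m\,e(x)}$, where $i$ does not depend on $x$ and $i+e(x)\le D$. Hence $\pi(x)$ is proportional to the rational number $\xi^{(m+1)e(x)}$ on the support of $\alpha$. The same holds for $\beta$ and $\pi'$. With common denominators, these numbers and the sums in Lemma 10 have $O(\log N)$ bits. Test (8) is decided exactly by taking $r$-th powers. Each such operation costs $\log^{O(1)}N$ time.

**Time.** Suppose the preprocessing succeeded. Expanding a state costs $O(N^{7/4})$ for the probes and $2^{O(kD^2)}N\log^{O(1)}N$ for everything else. So building and rounding the plan takes $O(N^{15/8})$ time.

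By (11) and Lemma 7(1), the scanned exceptional sets have total size at most $2^DN^2/L\le2^{-D}N^2$. By (10) and Lemma 10, the abandoned rectangles have total size $N^2/2^{\Omega(D)}$. The query therefore takes time $N^2/2^{\Omega(D)}$.

## 5. Proofs of the main results

*Proof of Theorem 1.* Let the preprocessing of Section 3 take time $O(N^{c_0})$, with $c_0\ge2$. Let $N$ be the largest power of 16 that is at most $n^{\delta/c_0}$. Bounded $n$ is handled by brute force.

As in [HKNS, LW], pad $M$ and cut it into $O((n/N)^2)$ blocks of size $N\times N$, using $+\infty$ for the padding. Preprocessing all blocks takes $O(n^{2+\delta})$ time.

To answer a query, query every block and combine the row minima. This takes time $n^2/2^{\Omega(D)}+O(n^2/N)$. Since $\log N=\Theta(\log n)$, the stated bounds follow.

In the randomized version there are $O(n^2)$ live nodes in all. Each fails with probability at most $2N2^{-L}$, where $L=2^{\Omega(\sqrt{\log n})}$. So all of them succeed with probability $1-n^{-\omega(1)}$. This event does not depend on the queries. A failure can only cause a brute-force computation in $O(n^2)$ total time, so the answers are always correct. $\square$

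*Proof of Corollary 2.* A min-plus matrix product is one preprocessing step, with $\delta=1/2$, followed by $n$ queries. APSP takes $\lceil\log_2n\rceil$ min-plus squarings, and the logarithmic factor is absorbed in the saving.

For Viterbi decoding, let $M(x,y)$ be the negative log-probability of a transition from $y$ to $x$. Let $e_i(x)$ be the negative log-probability that state $x$ emits the $i$-th observation. The recurrence $v_i=(M\star v_{i-1})+e_i$ uses one query per observation, and the minimizing columns are the back-pointers. $\square$

We leave open whether deterministic preprocessing can also achieve the saving $2^{\Omega(\sqrt{\log n})}$.

## References

- [AASW] A. Abboud, S. Akmal, R. Safier, N. Wallheimer. Lower bounds for structured OMv, APSP, and triangle detection. arXiv:2611.39095.
- [AFKLM] A. Abboud, N. Fischer, Z. Kelley, S. Lovett, R. Meka. New graph decompositions and combinatorial Boolean matrix multiplication algorithms. STOC 2024; arXiv:2311.09095.
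- [AV] J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- [BT] A. Backurs, C. Tzamos. Improving Viterbi is hard: better runtimes imply faster clique algorithms. ICML 2017; arXiv:1607.04229.
- [C] T. M. Chan. Orthogonal range searching in moderate dimensions: k-d trees and range trees strike back. *Discrete Comput. Geom.* 61 (2019).
- [CFR] M. Cairo, G. Farina, R. Rizzi. Decoding hidden Markov models faster than Viterbi via online matrix-vector (max,+)-multiplication. AAAI 2016; arXiv:1512.00077.
- [CIMY] T. M. Chan, R. Itakura, Z. Ma, Y. Yu. 3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized. arXiv:2610.42012.
- [CLW] P. Cui, Y. Liu, D. P. Woodruff. Combinatorial Boolean matrix multiplication in $n^3/2^{\Omega(\sqrt{\log n})}$ time. arXiv:2611.06717.
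- [GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
- [HKNS] M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
- [KL] Z. Kelley, X. Lyu. More efficient sifting for grid norms, and applications to multiparty communication complexity. arXiv:2505.01587.
- [KLM] Z. Kelley, S. Lovett, R. Meka. Explicit separations between randomized and deterministic number-on-forehead communication. STOC 2024.
- [KM] Z. Kelley, R. Meka. Strong bounds for 3-progressions. FOCS 2023.
- [LW] K. G. Larsen, R. Williams. Faster online matrix-vector multiplication. SODA 2017; arXiv:1605.01695.
- [S] M. Sion. On general minimax theorems. *Pacific J. Math.* 8 (1958).
- [SB] S. Shalev-Shwartz, S. Ben-David. *Understanding Machine Learning.* Cambridge University Press, 2014.
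- [W1] R. Williams. Matrix-vector multiplication in sub-quadratic time (some preprocessing required). SODA 2007.
- [W2] R. Williams. Faster all-pairs shortest paths via circuit complexity. STOC 2014; arXiv:1312.6680.
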